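# The moduli space of unfolded parabolic points and saddle-nodes in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which unfolded nonlinear Stokes data come from an analytic family. We do this for generic unfoldings of parabolic fixed points, and for generic unfoldings of planar saddle-nodes under orbital equivalence. The codimension is arbitrary and the center manifold may diverge. In both cases the answer is the same identity between ordered compositions of the Stokes maps. The main new tool is a holomorphic slice for the action of changes of coordinates.

## 1. Introduction

When simple singular points merge, the Stokes data of the limit can be unfolded. Lambert and Rousseau [LR08] did this for the hypergeometric equation and its Riccati system, whose saddle-nodes in general have divergent center manifolds. They needed two sectors to cover the parameter space. They found different unfolded multipliers on the two sectors, related by $\lambda^+\mu^+=\lambda^-\mu^-$, and they expected similar phenomena for general $k$-summable singularities.

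The general problem has two parts. The first is to show that the unfolded data classify the unfolding. For parabolic points this is due to Mardešić–Roussarie–Rousseau [MRR] in codimension one, to Ribón [Ri] for one-parameter families, and to Rousseau [R15] in codimension $k$. For saddle-nodes it is due to Rousseau–Teyssier [RT08].

The second part is the *realization problem*: find all relations between the data on different parameter sectors, and so identify the moduli space. It has been solved for:

- parabolic points of codimension one (Christopher–Rousseau [CR]);
- nonresonant linear systems (Lambert–Rousseau [LR13], Hurtubise–Rousseau [HR]);
- saddle-node unfoldings with an analytic center manifold (Rousseau–Teyssier [RT21]).

Two cases are stated as open in [RT21, §1.3]: parabolic points of codimension $k>1$, and saddle-nodes without an analytic center manifold. The first is again stated as open in [R23].

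**We solve both** (Theorem A). Our compatibility condition extends the one in [CR], which compares the data with Glutsyuk's invariants [G].

The obstacle for $k>1$ is that realizations over different sectors must be glued and then extended across the discriminant. We construct a normal form that is holomorphic in the system and invariant under conjugacy (Theorem B). After this, the gluing is automatic and Riemann's extension theorem applies. In particular, we assume nothing except boundedness at the nonzero points of the discriminant.

For saddle-nodes we treat the foliation only, not the time parametrization.

## 2. Definitions and results

### 2.1. Prepared families

Fix $k\ge1$ and a holomorphic germ $\mu(\varepsilon)$ at $0\in\mathbb C^k$. Put
$$P(x)=x^{k+1}+\varepsilon_{k-1}x^{k-1}+\dots+\varepsilon_0,\qquad v(x)=\frac{P(x)}{1+\mu x^k}.$$
Let $\phi^\zeta$ be the flow of $v\partial_x$, and let $x_0,\dots,x_k$ be the roots of $P$. Write $\|\varepsilon\|=\max|x_a|$ and $\operatorname{tr}c=\sum_a c(x_a)$. Let $\Delta$ be the discriminant locus, $\lambda\cdot\varepsilon$ the parameter with roots $\lambda x_a$, and $D_r=\{|x|<r\}$.

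A *prepared system* is a map or a vector field
$$\text{(P)}\quad f(x)=\phi^{1+Q(x)}(x),\qquad\qquad \text{(S)}\quad X=v\partial_x+(-2\pi i y+Q(x,y))\partial_y,$$
where $Q=P\rho$ with $\rho$ holomorphic. If $\rho$ is a holomorphic germ in all variables, including $\varepsilon$, we have a *prepared family*.

Every generic unfolding of a parabolic point of codimension $k$ is conjugate to a family whose fixed points are the $x_a$, with multipliers $e^{v'(x_a)}$ [R15]. This is the form (P). Every generic unfolding of a saddle-node of codimension $k$ is orbitally equivalent to a family
$$P\partial_x+\big(PR_0+y(1+\mu x^k)+y^2R_2\big)\partial_y$$
by [RT08]. Dividing by $1+\mu x^k$, linearizing in the fibres, and rescaling $x$ and time gives the form (S).

An *admissible change* is a map
$$\text{(P)}\quad g(x)=\phi^{c(x)}(x),\qquad\qquad\text{(S)}\quad g(x,y)=\big(x,\ e^{2\pi i c(x)}y+P\xi(x,y)\big).$$
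Such changes preserve prepared systems. In case (P), the function $\tilde Q$ of $g_*f$ satisfies
$$\tilde Q\circ g=Q+c\circ f-c.\tag{1}$$
Put $\chi(g)=\operatorname{tr}c$; this is additive under composition. Call $g$ *strict* if $\chi(g)=0$. Every admissible change is a strict change followed by a symmetry of the model $Q=0$, namely a change with $c$ constant and $\xi=0$. Two families are *strictly equivalent* if they are conjugate by a holomorphic family of strict changes.

A strict change at $\varepsilon=0$ extends to such a family: replace $x^{k+1}$ by $P$ and $c$ by $c-\operatorname{tr}c/(k+1)$.

### 2.2. Rays and zones

Let $t(x)=\int_\infty^x dx/P$ and fix a *slope* $\alpha\in[\pi/4,3\pi/4]$. The *rays* $\gamma_0,\dots,\gamma_{2k-1}$ issue from $\infty$ and are defined by
$$t(\gamma_j(s))=(-1)^je^{i\alpha}s\quad(s>0),\qquad \arg\gamma_j(0^+)=\frac{(1-j)\pi-\alpha}{k}.$$
Let $\Gamma$ be the closure of their union.

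We use the following theorem of Douady–Estrada–Sentenac [DES]; see also [BD]. Suppose that $\varepsilon\notin\Delta$ and that no ray returns to $\infty$. This condition is open, and it implies:

- Each ray tends to a root, and $\mathbb C\setminus\Gamma$ has $k$ components, called *zones*.
- The function $t$ maps each zone biholomorphically onto a strip parallel to $e^{i\alpha}$. Each boundary line consists of two rays meeting at a *corner*, which corresponds to $\infty$.
- The two ends of each strip correspond to roots. The graph with the roots as vertices and the zones as edges is a tree.

Let $\Omega_\alpha$ be the set of such $\varepsilon$ for which all strips have width greater than $\delta\|\varepsilon\|^{-k}$. It is open and invariant under $\varepsilon\mapsto\lambda\cdot\varepsilon$ for $\lambda>0$. When $\varepsilon=0$ there are $2k$ zones, and they are half-planes in $t$.

For a nonempty proper set $I$ of roots, put $\varpi_I=2\pi i\sum_{a\in I}1/P'(x_a)$.

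**Lemma 1.** If $\mathsf A$ is a finite set of at least $2^k$ slopes and $\delta>0$ is small, then $\bigcup_{\alpha\in\mathsf A}\Omega_\alpha=\mathbb C^k\setminus\Delta$.

*Proof.* A returning ray, or the segment joining the two corners of a zone, is a Jordan curve through $\infty$ that is straight in $t$. By the residue theorem its $t$-vector is some $\pm\varpi_I$. Its length is at least a constant times $\|\varepsilon\|^{-k}$. Indeed, when $\|\varepsilon\|=1$, the map $t$ is near $\infty$ a $k$-fold branched cover of a disc of uniform radius.

Since $\varpi_{I^c}=-\varpi_I$, there are at most $2^k-1$ lines $\mathbb R\varpi_I$. So some slope in $\mathsf A$ makes an angle with all these lines that is bounded below in terms of $\mathsf A$ alone. ∎

Fix such $\mathsf A$ and $\delta$.

**Conventions.** The metric $|dt|$ is comparable with $|dx|/|x|^{k+1}$ for $|x|\ge2\|\varepsilon\|$. The widths tend to infinity as $\varepsilon\to0$ in $\Omega_\alpha$. Hence the flat ball of fixed radius $R$ about $\infty$ is eventually the union of the half-discs about the corners. Thus $x$ is small exactly when $t$ is far from the corners, uniformly in small $\varepsilon$.

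We always choose $R$ large or $r$ small first, and then take $\varepsilon$ small. Constants $C$ are independent of these choices. The letter $\eta$ denotes a bound tending to $0$ as $R\to\infty$ or $r\to0$.

Each $\gamma_j$ extends univalently to $\mathcal T=\{\operatorname{Re}s>R-10,\ |\operatorname{Im}s|<10\}$. The images are disjoint and are called *tubes*. Near $x=0$, the real flow of $v$ crosses each ray transversally, from the side we call $-$ to the side we call $+$.

### 2.3. The modulus

A *datum* $\psi$ consists of maps, indexed by $\alpha\in\mathsf A$ and $0\le j<2k$, of the form
$$\psi_j^\alpha(h)=h+h^2A_j^\alpha(h,\varepsilon)\quad(j\text{ even}),\qquad \psi_j^\alpha(h)=h+A_j^\alpha(1/h,\varepsilon)\quad(j\text{ odd}).\tag{2}$$
Each $A_j^\alpha$ is bounded and holomorphic on the product of a disc about $0$ with the set of small $\varepsilon\in\Omega_\alpha$. It has a limit as $\varepsilon\to0$, and the limit is independent of $\alpha$. In case (S), the odd maps are required to be translations. Data are regarded as germs.

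Let $\tau$ denote a primitive of $dx/v$. Along $\gamma_j$, choose the branch $\tau_j$ with $\tau_j-\mu\log x\to0$ at $\infty$, using the argument specified above. Put
$$E_j=e^{2\pi i\tau_j},\qquad \psi^{[q]}(h)=q^{-1}\psi(qh),\qquad J_j(x,h)=\psi_j^{[E_j(x)]}(h).$$
Since $d\tau=(1+\mu x^k)dt$, we have $|E_j(\gamma_j(s))|^{(-1)^j}\le Ce^{-2\operatorname{Re}s}$. So for large $R$,
$$|J_j(\gamma_j(s),h)-h|\le e^{-\operatorname{Re}s}\qquad(s\in\mathcal T).\tag{3}$$
Here $h$ lies in any fixed compact subset of $\mathbb C^*$ in case (P), or of $\mathbb C$ in case (S).

A *sectorial family* consists of prepared systems on a common domain, for small $\varepsilon\in\Omega_\alpha\cup\{0\}$. We require $\rho$ to be bounded, holomorphic in $\varepsilon\in\Omega_\alpha$, and continuous at $\varepsilon=0$.

Let $y=1$ in case (P), and let $y$ range over a fixed disc $|y|<r'$ in case (S). A *normalizer with jumps $\psi^\alpha$* is a collection of holomorphic functions $w=w_\varepsilon(x,y)$, for $x\in D_r\setminus\Gamma$, such that:

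- **(N0)** $w\to y$ as $(x,\varepsilon)\to0$, uniformly in $y$.
- **(N1)** $H=e^{2\pi i\tau}w$ is a first integral.
- **(N2)** The boundary values on $\gamma_j$ satisfy $w^+=J_j(x,w^-)$.
- **(N3)** $w\to e^{2\pi i\kappa_a}y$ as $x\to x_a$, where the $\kappa_a$ are small and $\sum_a\kappa_a=0$.

By (N2), each branch of $w$ continues across a ray through its tube, as $J_j^{\pm1}(x,w)$. The continued branches still satisfy (N0) and (N3). In case (P), (N1) means $H(f(x))=H(x)$, with $H$ continued along the flow from $x$ to $f(x)$.

A prepared family *has modulus $\psi$* if it has a normalizer with jumps $\psi^\alpha$ for each $\alpha\in\mathsf A$. These are the unfolded Écalle–Voronin and Martinet–Ramis maps of [R15, RT08]. We have absorbed their linear parts into the $E_j$, and we have fixed their common rescaling by the condition $\sum\kappa_a=0$.

### 2.4. The compatibility condition

Call $\varepsilon\notin\Delta$ *hyperbolic* if $|\operatorname{Re}(1/v'(x_a))|>1$ for all $a$. A *bridge* is a real trajectory $\ell(\sigma)=\phi^\sigma(x)$, $\sigma\in\mathbb R$, that lies in $D_r$ and runs from one root to another.

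Suppose that $\ell$ crosses the rays $\gamma_{j_n}$ of slope $\alpha$ at times $\dots<\sigma_n<\sigma_{n+1}<\cdots$. Define
$$G^\alpha_\ell=\cdots\circ(\psi^\alpha_{j_{n+1}})^{[q_{n+1}]}\circ(\psi^\alpha_{j_n})^{[q_n]}\circ\cdots,\qquad q_n=e^{-2\pi i\sigma_n}E_{j_n}(\ell(\sigma_n)).\tag{4}$$
The indices $j_n$ and the numbers $q_n$ are computed from the model field $v$ alone. Lemma 7 shows that (4) converges for small $r$.

**Definition.** A datum is *compatible* if the following holds for some sufficiently small $r$. For all $\alpha,\beta\in\mathsf A$ and all small hyperbolic $\varepsilon\in\Omega_\alpha\cap\Omega_\beta$, there are numbers $\nu_0,\dots,\nu_k$, with $|\nu_a|<1/100$ and $\sum\nu_a=0$, such that
$$G_\ell^\beta(e^{2\pi i\nu_a}h)=e^{2\pi i\nu_b}\,G_\ell^\alpha(h)\qquad(|h|=1)\tag{C}$$
for every bridge $\ell$ from $x_a$ to $x_b$. No regularity of the $\nu_a$ in $\varepsilon$ is required.

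**Theorem A.** Fix any $k\ge1$ and any $\mu$. In both cases (P) and (S), every prepared family has a unique modulus, and the modulus defines a bijection
$$\{\text{prepared families}\}/\text{strict equivalence}\ \longrightarrow\ \{\text{compatible data}\}.$$
In particular, a datum is realized by an analytic unfolding if and only if it is compatible.

The new assertion is the description of the image. Existence and injectivity of the modulus are essentially in [R15, RT08]. We prove them too, because we need them with our normalization.

**Theorem B.** Let $S_0$ be a prepared system with $\varepsilon=0$, defined near the closure of a small disc or bidisc $U$ about $0$. Regard prepared systems on $U$ as points $(\varepsilon,\rho)\in\mathbb C^k\times H^\infty(U)$.

For $S$ near $S_0$ there are strict changes $z_S$, defined on a fixed smaller domain and holomorphic in $S$, such that $N(S)=(z_S)_*S$ satisfies
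$$N(g^*S)=N(S)$$
whenever $S$ and $g^*S$ are near $S_0$ and $g$ is a strict change uniformly near the identity on $U$.

## 3. Proof of Theorem B

Every orbit through the boundary of a small neighborhood of the singularity also meets a much smaller neighborhood. We use this to enlarge the domain of a coordinate in a way that commutes with conjugacy. The gain of domain produces a compact operator, as in the finiteness arguments of Cartan–Serre and Douady.

By a *coordinate* we mean a map $z=x+P\xi(x)$ in case (P), or $z=(x,y+\xi(x,y))$ in case (S), with $\xi$ small. In case (P), these are the admissible changes near the identity. In case (S), we extend $\chi$ to coordinates by
$$\chi(z)=\tfrac1{2\pi i}\operatorname{tr}\log(1+\xi_y(x,0)).$$
In both cases $\chi(z\circ g)=\chi(z)+\chi(g)$ for admissible $g$ near the identity.

**Lemma 2.** A strict change preserving $S_0$ is the identity. The differential of $z\mapsto(z_*S_0,\chi(z))$ at the identity is injective.

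*Proof.* (P) By (1), the invariance equation is $c\circ f-c=Q\circ g-Q$. Its linearization is $c\circ f-c=vQ'c$. In both problems $c(0)=0$. Suppose $c=px^n+\cdots$ with $p\ne0$ and $n\ge1$. The left side begins with $npx^{n+k}$, while the right side is $O(x^{n+2k+1})$. This is impossible.

(S) The invariance equation is $X\xi+2\pi i\xi=Q(x,y+\xi)-Q(x,y)$. Its linearization has right side $Q_y\xi$. In both problems $\xi_y(0,0)=0$. If $\xi\neq0$, let $x^n$ be the largest power of $x$ dividing it. Then
$$v\xi_x-2\pi i(y\xi_y-\xi)\equiv0\pmod{x^{n+k+1}}.$$
The coefficient of $x^n$ gives $\xi=px^ny+O(x^{n+1})$ with $p\ne0$, so $n\ge1$. The coefficient of $x^{n+k}y$ gives $np=0$, a contradiction. ∎

**Lemma 3.** There are discs or bidiscs $U_1\Subset U_2\Subset U$ and a holomorphic map $T$, defined near $(S_0,\mathrm{id})$, that sends a system $S$ and a coordinate $z$ on $U_1$ to a coordinate $T(S,z)$ on $U_2$. It satisfies $T(S_0,\mathrm{id})=\mathrm{id}$ and
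$$T(g^*S,z\circ g)=T(S,z)\circ g\tag{5}$$
on $U_1$, whenever $g$ is admissible and near the identity on $U$, and $z$ is near the identity on $U_2$.

*Proof in case (P).* Write $S_0=f_0$ and $S=f$. Take $r_1<r_2<r_3$ small, and set $U_1=D_{r_1}$ and $U_2=D_{r_2}$.

By the Leau–Fatou flower theorem, each point of $\partial D_{r_3}$ tends to $0$ under forward or backward iteration of $f_0$, without leaving a compact subset of $U$. So we can cover this circle by finitely many arcs $V_n$, each with an integer $m_n$ such that $f_0^{m_n}(\overline V_n)\subset U_1$. Near $\overline V_n$ put
$$Z_n=f_0^{-m_n}\circ z\circ f^{m_n}.$$
These maps depend holomorphically on $(S,z)$ and equal the identity at $(S_0,\mathrm{id})$.

Let $(\theta_n)$ be a smooth partition of unity subordinate to the arcs. For $p\in\partial D_{r_3}$, let $\omega(p)$ be the solution near $p$ of
$$\sum_n\theta_n(p)Z_n(\omega(p))=p.$$
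The parametrized curve $\omega$ is $C^1$-close to the identity and holomorphic in $(S,z)$. Replacing $(S,z)$ by $(g^*S,z\circ g)$ replaces $Z_n$ by $Z_n\circ g$, and therefore replaces $\omega$ by $g^{-1}\circ\omega$.

We now weld the exterior of the circle to the interior of $\omega$. Extend $\omega-\mathrm{id}$ inward with a fixed radial cutoff. This gives a diffeomorphism $\hat\omega$, defined on $\overline D_{r_3}$ and equal to the identity on $U_2$. Extend its Beltrami coefficient by zero, and let $W(x)=x+O(1/x)$ be the normalized solution of the Beltrami equation.

Then $Z=W\circ\hat\omega^{-1}$ is conformal inside $\omega$. By uniqueness for the Beltrami equation, $Z$ does not depend on which quasiconformal extension $\hat\omega$ is used. The extension $g^{-1}\circ\hat\omega$ of $g^{-1}\circ\omega$ has the same Beltrami coefficient as $\hat\omega$. So $Z$ transforms into $Z\circ g$. On $U_2$ we have $Z=W$, which is holomorphic in $(S,z)$ by the Ahlfors–Bers theorem.

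Finally, $1,Z,\dots,Z^k$ is a basis of $\mathcal O(U_2)/(P)$. So there is a unique polynomial $F$ of degree at most $k$ with $F\circ Z\equiv x\pmod P$. Since $g\equiv x\pmod P$, replacing $Z$ by $Z\circ g$ does not change $F$. Put $T=F\circ Z$.

*Proof in case (S).* Write $S_0=X_0$ and $S=X$. Choose bidiscs $U_1\Subset U_2\Subset U_3\Subset U$, where $U_n=D_{r_n}\times D_{r_n'}$ and $r_3$ is small compared with $r'_3$.

Let $|x|=r_3$. One of the two directions $e^{-i\pi/4}$, $e^{-3i\pi/4}$ makes an angle at most $3\pi/4$ with $t(x)=-1/(kx^k)$. Follow the flow of $X_0$ in that direction of complex time. Then $|t|$ stays above half its initial value and tends to infinity. Also
$$\frac{d|y|}{d\sigma}\le-4|y|+C|x|^{k+1},$$
where $\sigma$ is the modulus of the time. So $\{x\}\times\overline D_{r_3'}$ flows into $U_1$ within a compact subset of $U$.

Cover the circle by arcs $V_n$, with complex times $\zeta_n$ that carry $\overline V_n\times\overline D_{r_3'}$ into $U_1$. Let $Z_n$ be the $y$-component of
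$$\exp(-\zeta_nX_0)\circ z\circ\exp(\zeta_nX).$$
With a partition of unity as before, put $Z(x,y)=\sum\theta_n(x)Z_n(x,y)$ for $|x|=r_3$. Again $Z$ transforms into $Z\circ g$, and $Z=y$ at $(S_0,\mathrm{id})$.

Let $\Pi$ be the projection onto nonnegative Fourier modes. It is bounded on $C^{1/2}(\partial D_{r_3})$. For $|h|\le(r_2'+r_3')/2$, the equation
$$\Pi\big[Z(x,\omega_h(x))\big]=h$$
has a unique solution $\omega_h\in\Pi C^{1/2}$ near the constant $h$. This follows from the contraction principle, since $Z-y$ is small. The solution is holomorphic in $(S,z,h)$, and it extends holomorphically to $x\in D_{r_3}$.

Define $T$ on $U_2$ as the inverse of $(x,h)\mapsto(x,\omega_h(x))$. The map $g^{-1}$ sends the graph of $\omega_h$ to the graph of a solution of the transformed equation. Uniqueness then gives (5). ∎

*Proof of Theorem B.* Parametrize coordinates on $U_1$ by $\xi$ in the disc or bidisc algebra $\mathcal B=A(U_1)$. Fix a small $U_0\Subset U_1$ and put
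$$\Lambda(S,z)=\big(z_*S|_{U_0},\ \chi(z)\big).$$
For strict $g$ we have $\Lambda(g^*S,z\circ g)=\Lambda(S,z)$.

Let $K$ and $\Lambda'$ be the $\xi$-differentials of $T$ and $\Lambda$ at $(S_0,\mathrm{id})$. The operator $K:\mathcal B\to\mathcal B$ factors through restriction from $U_2$, so it is compact. Thus $I-K$ is Fredholm of index zero. Since polynomials are dense in $\mathcal B$, the range of $I-K$ has a complement $M$ consisting of polynomials.

By Lemma 2, $\Lambda'$ is injective. The Hahn–Banach theorem therefore gives a bounded linear map $\mathcal E$, with values in $M$, such that $\mathcal E\Lambda'$ maps $\ker(I-K)$ isomorphically onto $M$.

Let $\Theta(S,z)$ be the coordinate whose $\xi$ is the polynomial $\mathcal E\big(\Lambda(S,z)-\Lambda(S_0,\mathrm{id})\big)$. Consider the equation
$$z=\Theta(S,z)\circ T(S,z).\tag{6}$$
Its linearization is $I-K-\mathcal E\Lambda'$. If $(I-K)\xi=\mathcal E\Lambda'\xi$, both sides vanish because they lie in complementary subspaces. Then $\xi=0$ by the choice of $\mathcal E$. The linearization is injective and has index zero, so it is invertible.

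The implicit function theorem gives a unique solution $\tilde z_S$ of (6) near the identity, holomorphic in $S$. By (6), it extends to $U_2$ and is near the identity there. For strict $g$ near the identity, (5) and the invariance of $\Lambda$ show that $\tilde z_S\circ g$ solves (6) for $g^*S$. Hence $\tilde z_{g^*S}=\tilde z_S\circ g$. It follows that $\Lambda(S,\tilde z_S)$ is unchanged when $S$ is replaced by $g^*S$.

It remains to make $\tilde z_S$ strict, by corrections that depend only on $\varepsilon$ and $\Lambda(S,\tilde z_S)$.

In case (S), the vertical component of $(\tilde z_S)_*S$ has a simple zero in each fibre. Compose $\tilde z_S$ with the fibrewise linearization that has derivative $1$ at this zero. The composite is linear over each root. It is therefore admissible for $\varepsilon\notin\Delta$, and for all $\varepsilon$ by continuity of division by $P$. The value of $\chi$ is unchanged.

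In both cases, finish by composing with the model symmetry $c\equiv-\chi(\tilde z_S)/(k+1)$. ∎

## 4. Elementary properties of normalizers

In case (P), we extend a normalizer to $y=e^{2\pi i\zeta}$, $|\zeta|<1/4$, by
$$w(x,y)=y\,w(\phi^\zeta x),$$
using the continuation of the branch at $x$. Properties (N0), (N2) and (N3) persist.

In both cases, the equation $\tilde H\circ g=H$ now reads
$$\tilde w(x,Y(x,y))=w(x,y).\tag{7}$$
Here $g=(x,Y)$ in case (S). In case (P), we take $y=1$ and $Y=e^{2\pi ic(x)}$.

We also use the following observation. Consider a strip of half-width $3$ parallel to $e^{i\alpha}$, or the part of it on one side of a level curve of $\operatorname{Im}\tau$. Over such a region, **every first integral is a holomorphic function of $H$**. In case (P), this holds because $\frac1{2\pi i}\log H$ is univalent and conjugates $f$ to translation by $1$. In case (S), restrict to $|w|<r'/2$. Each level set of $H$ is then a graph over a connected set $\{\operatorname{Im}\tau<\text{const}\}$.

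**Lemma 4.**

(a) Normalizers, and hence their jumps, are unique. At $\varepsilon=0$, a normalizer for one slope gives a normalizer for every slope, with the same jumps.

(b) Strict changes that are continuous at $\varepsilon=0$ transport normalizers without changing the jumps.

(c) Suppose two sectorial families have normalizers with the same jumps at a small $\varepsilon$. Then these two members are conjugate by a strict change, with domain and bound independent of $\varepsilon$.

*Proof.* (a) Apply the observation around the middle line of a zone. If $\varepsilon=0$, use instead a parallel line far from the corner. Two normalizers satisfy $\tilde H=F(H)$, with $F(h)/h$ holomorphic and bounded on $\mathbb C^*$. So $\tilde w/w$ is constant on each zone. By (N3) and the connectedness of the tree, all the constants equal $1$. At $\varepsilon=0$, use (N0) instead.

To change the slope at $\varepsilon=0$, replace $w$ by $J_j^{\pm1}(x,w)$ between the two positions of $\gamma_j$.

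(b) Use (7) to define the transported normalizer.

(c) Solve (7) for $Y$, which is possible by (N0). By (N2), $Y$ has no jumps. It is bounded, so it extends across the roots. There $Y=e^{2\pi i(\kappa_a-\tilde\kappa_a)}y$. This proves strictness in case (P), and in case (S) when the roots are simple. In case (S) at $\varepsilon=0$, the conjugacy equation gives $yY_y\equiv Y\pmod P$, which is the required form. ∎

## 5. Existence of the modulus

The constructions in this section are standard [Sh, R15, RT08]. We include the uniform estimates that we need.

**Proposition 5.** Every prepared family has a modulus.

*Proof.* **Step 1: reduction to $Q=O(P^2)$.** In case (P), apply (1) with $c'=-Q/(f-x)$ and $\operatorname{tr}c=0$.

In case (S), first use $y\mapsto e^{2\pi ic}y$, where $2\pi i\,vc'=-Q_y(x,0)$ and $\operatorname{tr}c=0$. This removes the linear term of $\rho=\sum\rho_n(x)y^n$. Then use
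$$y\mapsto y+P\sum_{n\ne1}\frac{\rho_n\,y^n}{2\pi i(n-1)-P'/(1+\mu x^k)}.$$
All these changes are strict, so Lemma 4(b) applies.

**Step 2: the domain.** In a zone, write $t=p+qe^{i\alpha}$, with corners $(0,0)$ and $(p_1,q_1)$, where $p_1>0$. Let $L$ be the line $p=p_1/2$, and put
$$\Sigma=\{-20<p<p_1+20,\quad |q|+p/2>R,\quad |q-q_1|+(p_1-p)/2>R\}.$$
This simply connected domain contains every point of the strip at distance more than $3R$ from the corners.

On the unit neighborhood of $\Sigma$, the map $x(t)$ is at most two-to-one and $|x|\le\eta$. Since $dx/dt=P$, the area integral of $|P|^2$ over this neighborhood is at most $\eta$. The mean value inequality gives
$$\sum_n|P(x(t_n))|^2\le\eta,\qquad\int|P(x(t))|^2\,|dt|\le\eta\tag{8}$$
for every $\frac12$-separated sequence in $\Sigma$ and along every segment or line in $\Sigma$. The same bounds hold with $|Q|$ or $|\partial_tQ|$ in place of $|P|^2$.

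**Step 3, case (P).** In the coordinate $\tau$, the map is $\tau\mapsto\tau+1+Q$. The formula
$$\Theta(\tau+\sigma)=\tau+\sigma+\sigma Q(\tau)\qquad(\tau\in\tau(L),\ 0\le\sigma\le1)$$
parametrizes a fundamental strip. The Beltrami coefficient $m$ of $\Theta$, viewed on $\mathbb C/\mathbb Z$, satisfies $\|m\|_1+\|m\|_\infty\le\eta$.

Let $\mathcal K$ be convolution with $\cot\pi\tau$ on this cylinder. Then $\bar\partial\mathcal K=I$, and $\partial\mathcal K$ is bounded on $L^2$ and $L^4$. Solve $n=m+m\,\partial\mathcal Kn$ by a Neumann series in $L^2\cap L^4$. The Cauchy–Schwarz inequality also gives $\|n\|_1\le\eta$. Therefore $|\mathcal Kn|\le\eta$, and $\mathcal Kn$ has limits at both ends of the cylinder.

The map $(\mathrm{id}+\mathcal Kn)\circ\Theta^{-1}=\tau+u$ is holomorphic and conjugates $f$ to translation by $1$. Each point of $\Sigma$ reaches the fundamental strip by steps $\pm1+O(\eta)$ without leaving $\Sigma$. So the equation $u=u\circ f+Q$ extends $u$ to $\Sigma$. By (8), $|u|\le\eta$. Since $Q\to0$ at the ends, $u$ still has limits there. Put $w=e^{2\pi iu}$.

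For dependence on $\varepsilon$, keep $L$ fixed in the $t$-plane near a given parameter. The map $t+\sigma\mapsto\tau(t)+\sigma(1+Q)$, for $t\in L$, has a small Beltrami coefficient that is holomorphic in $\varepsilon$. By Ahlfors–Bers, $u(t)-u(t_0)$ is holomorphic in $\varepsilon$ for $t,t_0\in L$. By Vitali's theorem, the same holds on $\Sigma$ and for the limits at the ends.

**Step 3, case (S).** From $t\in\Sigma$, go to $L$ in the direction $\pm2+e^{i\alpha}$ and then follow $L$ upward. This *ascending path* stays in $\Sigma$, and $\operatorname{Im}\tau$ increases along it at a definite rate. Define descending paths in the same way, using $\pm2-e^{i\alpha}$.

By (8) and the contraction principle, the equation
$$y_c(t)=-\int_{\text{ascending}}e^{2\pi i(\tau'-\tau)}Q\big(x(t'),y_c(t')\big)\,d\tau'$$
has a holomorphic solution with $|y_c|\le\eta$. Its graph is invariant, and $y_c\to0$ at both ends.

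For $\hat y=y-y_c$, the differential equation becomes $d\hat y/d\tau=\hat y(-2\pi i+\hat Q)$, with $|\hat Q|\le C|P|^2$. Solutions decay exponentially along descending paths. Put
$$w=\hat y\,\exp\int_{\text{descending}}\hat Q\,d\tau,$$
where the integral follows the solution through the given point.

Then $w$ is holomorphic, also in $\varepsilon$. It satisfies (N1) and $|w-y|\le\eta$. At the lower end, $w\to y$. At the upper end, dominated convergence gives $w\to y\exp\int_L\hat Q|_{\hat y=0}\,d\tau$, with $L$ oriented downward.

**Step 4: normalization and jumps.** The zones form a tree. So we can multiply their functions $w$ by unique constants $1+O(\eta)$ to obtain (N3). The result does not depend on $R$. Letting $R\to\infty$ in the estimate $|w-y|\le\eta$ proves (N0).

By the observation in §4, $E_jw^+=\psi_j(E_jw^-)$ along $\gamma_j$ for some holomorphic $\psi_j$. It is defined on a punctured neighborhood, of uniform size, of $0$ for even $j$ and of $\infty$ for odd $j$. In case (S) it is entire for odd $j$. On the punctured neighborhood, $\psi_j(h)/h$ is uniformly bounded, and by (N3) it tends to $1$ at the puncture. So $\psi_j$ has the form (2), with $A_j$ bounded and holomorphic in $\varepsilon$. In case (S), the odd maps are translations.

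As $\varepsilon\to0$, Montel's theorem gives subsequential limits of $w$ and $\psi_j$. Each limit is a normalizer at $\varepsilon=0$ together with its jumps. By Lemma 4(a), the limit exists and its jumps do not depend on $\alpha$. ∎

## 6. Realization for one slope

We use a Cauchy integral fixed point method in the spirit of [ST, RT21].

**Proposition 6.** For every datum $\psi$ and every $\alpha\in\mathsf A$, there is a sectorial family that has a normalizer with jumps $\psi^\alpha$.

*Proof.* Consider functions $\varphi_j$ on $[R,\infty)$ that vanish at $R$, with the norm $\|\varphi\|=\max_j\|e^{s/2}\varphi_j\|_{C^{1/2}}$. For $|x|<1$ put
$$\mathcal C\varphi(x)=\frac{e^{i\alpha}}{2\pi i}\sum_j\int_R^\infty\frac{P(x)}{x-\gamma_j(s)}\,\varphi_j(s)\,ds.$$

We first bound the kernel uniformly in $\varepsilon$, however much the rays spiral. Suppose $x\notin\gamma_j(\{|s'-s|<1\})$. Koebe's theorem gives $|x-\gamma_j(s)|\ge|P(\gamma_j(s))|/4$. Also $|P(x)-P(\gamma_j(s))|\le C|x-\gamma_j(s)|$. Hence the kernel is bounded by $C$. By the maximum principle,
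$$\frac{e^{i\alpha}P(\gamma_j(s'))}{\gamma_j(s')-\gamma_j(s)}-\frac{(-1)^j}{s'-s}$$
is then holomorphic and bounded by $C$ for all $s'\in\mathcal T$.

So on each tube, $\mathcal C$ is the usual Cauchy transform on a line plus an operator with a bounded holomorphic kernel. The Plemelj–Privalov theorem gives
$$|\mathcal C\varphi|\le C\|\varphi\|,\qquad\|(\mathcal C\varphi)^\pm\circ\gamma_j\|_{C^{1/2}}\le C\|\varphi\|,\qquad(\mathcal C\varphi)^+-(\mathcal C\varphi)^-=\varphi_j\ \text{ on }\gamma_j.$$

Let $\theta$ be a smooth function equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Take $y=1$ in case (P) and $|y|<1$ in case (S). For $\|W_j-y\|_{C^{1/2}}\le1/4$, put
$$\varphi_j(s)=\theta(s-R)\big(J_j(\gamma_j(s),W_j(s))-W_j(s)\big).$$
By (3) and Cauchy's estimates, the size and the Lipschitz constant of $W\mapsto\varphi$ are at most $Ce^{-R/2}$. Hence
$$W_j\mapsto y+(\mathcal C\varphi)^-\circ\gamma_j$$
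is a contraction for large $R$. Fix such an $R$.

The fixed point is holomorphic in $(y,\varepsilon)$, because the iterates are. It is continuous at $\varepsilon=0$, by the Arzelà–Ascoli theorem, dominated convergence and uniqueness.

The function $w=y+\mathcal C\varphi$ satisfies (N2) on a small disc. To check (N0) and (N3), split $\varphi$ by a cutoff at $s=R'$. The tail contributes $O(e^{-R'/2})$. Because of the factor $P(x)$, the remaining part tends to $0$ as $x\to x_a$, and also as $(x,\varepsilon)\to0$. Thus (N0) and (N3) hold, with all $\kappa_a=0$.

Now define the system so that (N1) holds. In case (S), put
$$Q=2\pi iy-\frac{2\pi iw+vw_x}{w_y}.$$
In case (P), write $w=e^{2\pi iu}$ and let $Q(x)$ be the unique small solution of
$$Q+u(\phi^{1+Q}x)=u(x).$$
Since $H^+=\psi_j(H^-)$, both branches along a ray give the same $Q$. By (N3) and Cauchy's estimates in $\tau$, $Q$ tends to $0$ at the roots. So for $\varepsilon\in\Omega_\alpha$, $Q$ is holomorphic and divisible by $P$. The maximum principle shows that $\rho=Q/P$ is uniformly bounded and converges as $\varepsilon\to0$. ∎

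## 7. Bridges

**Lemma 7.** Let $r$ be small, and let $\varepsilon\in\Omega_\alpha$ be small and hyperbolic.

(a) Every real half-trajectory of $v$ that stays in $D_r$ tends to a root.

(b) A real trajectory in $D_r$ meets each $\gamma_j$ at parameters $s$ that are more than $1$ apart. Consequently (4) converges and is within $\eta$ of the identity. This holds on any fixed closed annulus about $0$ in case (P), and on any fixed disc in case (S).

(c) Suppose $\varepsilon_*\notin\Delta$ has $\operatorname{Im}\varpi_I\ne0$ for all $I$. Then for small $\lambda>0$, the parameter $\lambda\cdot\varepsilon_*$ is hyperbolic, and every point of $D_{r/20}$ has a half-trajectory that stays in $D_r$.

*Proof.* (a) Each root is a sink or a source. A periodic orbit has index one, so it would enclose exactly one root. Its period would be $\pm2\pi i/v'(x_a)$, which is not real. The claim follows from the Poincaré–Bendixson theorem.

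(b) Take a compact arc of the trajectory and two of its crossings that are consecutive along $\gamma_j$. The arcs of the trajectory and of the ray between them form a Jordan curve. The ray is transversal to the flow, so this curve has index one and encloses exactly one root $x_a$. Taking the imaginary part of $\oint dx/v$ gives
$$2|s-s'|\ge2\pi|\operatorname{Re}(1/v'(x_a))|>2\pi.$$
By (3), the deviations of the factors of (4) from the identity therefore have sum at most $\eta$.

(c) The period of $dx/v$ around $I$ is $\lambda^{-k}\varpi_I(\varepsilon_*)+O(1)$. Its imaginary part tends to infinity in modulus. In particular, $\lambda\cdot\varepsilon_*$ is hyperbolic.

On $r/20\le|x|\le r$ we have $\frac12\le|v|/|x|^{k+1}\le2$. So $\partial D_r$ has length at most $4\pi r^{-k}$ in the metric $|dx/v|$.

Suppose a trajectory through $D_{r/20}$ leaves $D_r$ in both directions. It cuts the disc in two. If both pieces contained roots, one of the periods above would have imaginary part at most $4\pi r^{-k}$ in modulus. This is false for small $\lambda$. So one piece contains no root, and Cauchy's theorem bounds the crossing time by $4\pi r^{-k}$. But reaching $D_{r/20}$ and returning takes time at least $(20^k-1)r^{-k}/k\ge19r^{-k}$. This is a contradiction. ∎

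Let $B_a$ be the set of points having a half-trajectory in $D_r$ that tends to $x_a$. It is open and connected, and it contains $x_a$. For $a\ne b$, the set $B_a\cap B_b$ is a union of bridges.

**Lemma 8.** Let $w$ be a normalizer with jumps $\psi^\alpha$, at a small hyperbolic parameter. There are functions $w_a(x,y)$, holomorphic for $x\in B_a$, such that:

1. $|w_a-y|\le\eta$ and $w_a(x_a,y)=e^{2\pi i\kappa_a}y$;
2. $e^{2\pi i\tau}w_a$ is a first integral near $x_a$;
3. $w_b(x,y)=G_\ell^\alpha(w_a(x,y))$ whenever $\ell$ is a bridge from $x_a$ to $x_b$ with $\ell(0)=x$.

*Proof.* Suppose $x_a$ is a sink. Let $\Pi_x$ be the composition (4) taken over the forward half-trajectory of $x$, and put $w_a=\Pi_x(w)$. For a source, use the inverse of the composition over the backward half-trajectory. Property 3 is then immediate.

Fix $x\in B_a\setminus\Gamma$. The flow from $x$ maps a thin horizontal half-strip of complex times into $D_r$. The preimages of the rays are disjoint curves crossing this half-strip transversally. So for small $\zeta$, the half-trajectories of $x$ and $\phi^\zeta x$ cross the same rays in the same order, and each $q_n$ is multiplied by $e^{2\pi i\zeta}$. Taking $\tau(x)=0$, we obtain, near $x$,
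$$e^{2\pi i\tau}w_a=\Pi_x(e^{2\pi i\tau}w).$$
Hence $w_a$ is holomorphic off $\Gamma$. By (N2), it has no jumps.

Lemma 7(b) gives the bound in property 1, so $w_a$ extends to $x_a$. As $x\to x_a$, all crossing parameters tend to infinity and $\Pi_x\to\mathrm{id}$. This gives the value at $x_a$.

Property 2 follows from the displayed identity. In case (P), continue it analytically from $x$ to $f(x)$. ∎

## 8. Proof of Theorem A

By Proposition 5 and Lemma 4, the modulus exists, is unique, and is invariant under strict equivalence.

**The modulus is compatible.** Apply Lemma 8 to the normalizers of one family for two slopes $\alpha,\beta$. We claim that $w_a^\beta/w_a^\alpha$ is constant.

In case (P), this quotient is holomorphic and invariant near a hyperbolic fixed point, so it is constant. In case (S), both functions solve $Xw=-2\pi iw$. Use as coordinates $w_a^\alpha$ and a linearizing coordinate for $v$. Then $X$ is linear, with a nonreal ratio of eigenvalues. Comparing power series proves the claim.

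Thus $w_a^\beta=e^{2\pi i\nu_a}w_a^\alpha$ on $B_a$, where $\nu_a=\kappa_a^\beta-\kappa_a^\alpha$. These numbers are small and have sum zero. Property 3 of Lemma 8 gives (C) on an open set of values of $h$. The identity theorem gives it for $|h|=1$.

**Every compatible datum is realized.** Let $S^\alpha_\varepsilon$ be the sectorial families of Proposition 6. By Lemma 4(a) and (c), their members at $\varepsilon=0$ are strictly conjugate. Extend these conjugacies holomorphically in $\varepsilon$, as in §2.1, and apply them. We may then assume that all the $S_0^\alpha$ equal one system $S_0$. Fix a small $r$.

Let $\varepsilon_*\in\Omega_\alpha\cap\Omega_\beta$ satisfy the hypothesis of Lemma 7(c). Such parameters are dense in the intersection. Indeed, each $\varpi_I$ is a nonconstant rational function of the roots, since it has a pole when a root in $I$ meets a root outside $I$.

Take $\varepsilon=\lambda\cdot\varepsilon_*$ with $\lambda$ small, and take the $\nu_a$ from (C). For $x\in B_a$, define $Y_a$ by
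$$w_a^\beta\big(x,Y_a(x,y)\big)=e^{2\pi i\nu_a}w_a^\alpha(x,y).$$
By property 1 of Lemma 8, this is possible for $y=1$ in case (P), and for $y$ in a fixed smaller disc in case (S).

On a bridge from $x_a$ to $x_b$, apply $G_\ell^\beta$ to both sides. Condition (C) and property 3 give
$$w_b^\beta(x,Y_a)=e^{2\pi i\nu_b}w_b^\alpha(x,y).$$
Hence $Y_a=Y_b$ on $B_a\cap B_b$.

By Lemma 7, the sets $B_a$ cover $D_{r/20}$. So the $Y_a$ define a change $g_\lambda$, as in (7), with domain and bound independent of $\lambda$ and $\varepsilon_*$. It conjugates $S_\varepsilon^\alpha$ to $S_\varepsilon^\beta$ near the roots, and hence everywhere. It is strict, because $c(x_a)=\nu_a+\kappa_a^\alpha-\kappa_a^\beta$.

Every limit of $g_\lambda$ as $\lambda\to0$ is a strict change preserving $S_0$. By Lemma 2 and Montel's theorem, $g_\lambda\to\mathrm{id}$ uniformly on a fixed smaller disc or bidisc $U$.

Apply Theorem B to $S_0$ and $U$. There is a ball $\mathbb B=\{\|\varepsilon\|<\text{const}\}$ such that each
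$$N^\alpha(\varepsilon)=N(S_\varepsilon^\alpha)$$
is bounded and holomorphic on $\Omega_\alpha\cap\mathbb B$. For $\varepsilon_*\in\mathbb B$ as above, Theorem B gives
$$N^\alpha(\lambda\cdot\varepsilon_*)=N^\beta(\lambda\cdot\varepsilon_*)$$
for all sufficiently small $\lambda$. Both sides are analytic in $\lambda\in(0,1]$, so the equality also holds at $\lambda=1$. By density, $N^\alpha=N^\beta$ on all of $\Omega_\alpha\cap\Omega_\beta\cap\mathbb B$.

By Lemma 1, the $N^\alpha$ define a bounded holomorphic family of prepared systems on $\mathbb B\setminus\Delta$. Riemann's extension theorem extends it to $\mathbb B$. By Lemma 4(b), its modulus is $\psi$.

**The modulus is injective.** Let $S_\varepsilon$ and $S_\varepsilon'$ have the same modulus. As before, we may assume $S_0=S_0'$. For $\varepsilon\in\Omega_\alpha$, Lemma 4(c) gives strict conjugacies on a fixed domain. By Lemma 2, they tend to the identity as $\varepsilon\to0$.

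Theorem B gives $N(S_\varepsilon)=N(S'_\varepsilon)$ on an open set, and hence identically. Then $z_{S'_\varepsilon}^{-1}\circ z_{S_\varepsilon}$ is a strict equivalence of the families. ∎

## 9. Holonomy of saddle-node unfoldings

The same condition (C) governs both problems. This gives an unfolded form of the Martinet–Ramis characterization of saddle-node holonomies [MR]. The *holonomy* of a family (S) is its return map, after time close to $1$, to a transversal $y=y_0$ with $y_0\ne0$ small.

**Corollary.** A prepared family (P) is conjugate by admissible changes to the holonomy of a prepared family (S) if and only if all its odd maps $\psi_j^\alpha$ are translations.

*Proof.* Let a family (S) have normalizer $w$ and modulus $\psi$. Its holonomy is prepared, because the return time equals $1$ at the roots. The holonomy has normalizer $w(x,y_0)/y_0$, and hence modulus $\psi^{[y_0]}$. Also, pulling back a family (P) by $\phi^c$, with $c$ constant in $x$, replaces its modulus $\psi$ by $\psi^{[e^{2\pi ic}]}$. These two facts prove necessity.

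Conversely, suppose $f_\varepsilon$ has modulus $\psi$ and the odd maps are translations. Then $\psi$ is a compatible datum for case (S), so Theorem A realizes it by a family $X_\varepsilon$. Choose $c$ with $e^{2\pi ic}=y_0$. The holonomy of $X_\varepsilon$ and the family $(\phi^c)^*f_\varepsilon$ have the same modulus, so they are strictly equivalent. ∎
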